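\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\mP}{\mathbb P}
\newcommand{\mE}{\mathbb E}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\title[Phase ordering for the Allen--Cahn equation]{Phase ordering and phase selection for the Allen--Cahn equation with Gaussian initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Allen--Cahn equation on $\R^d$, $d\ge1$, started from a mollified white noise of mean $h$. We prove that the energy per unit volume tends to zero. If $h=0$, then almost surely every point changes phase infinitely often. If $h\neq0$, however small, then the solution converges in probability to the pure phase having the sign of $h$.
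\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of the Allen--Cahn equation
\begin{equation}\label{e:AC}
\partial_t u=\Delta u+u-u^3 \qquad\text{on }(0,\infty)\times\R^d .
\end{equation}
The initial datum is $h+X$, where $h\in\R$ and $X$ is the convolution of a white noise with a non-negative mollifier. This is the standard continuum description of a ferromagnet quenched from high temperature to zero temperature, also known as \emph{model A} (see \cite{AC,Bray,OJK}). The constants $+1$ and $-1$ are the two pure phases.

The physical theory of phase ordering \cite{Bray} makes three basic predictions. First, the system \emph{orders}: at late times a given bounded region is very likely to lie inside one pure phase. Second, for $h=0$ the coarsening \emph{never stops}, and each point is visited by both phases again and again. Third, every bias $h\ne0$ \emph{selects} the corresponding phase. None of these follows from the gradient structure of \eqref{e:AC}. Dissipation of energy drives the solution towards the set of equilibria, but this set contains the constant $0$ and many periodic patterns. Moreover, for small $h>0$ the initial datum has arbitrarily large negative regions, and the mean of $u$ is not conserved.

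The same questions have a long history for the zero-temperature stochastic Ising model with initial density $p$. Such a model is said to be of type $\I$ when all spins flip infinitely often \cite{GNS}. For $p=1/2$ this holds on $\mathbb Z^2$ (see \cite{NNS,CDN}). De Santis and Lelli \cite{DL} proved it for a class of planar quasi-transitive graphs, and De Santis \cite{DS} treated one-dimensional ones. It is not known on $\mathbb Z^d$ for $d\ge3$. Selection of the plus phase is conjectured for all $p>1/2$ when $d\geq 2$. It is proved for $p$ near $1$ in \cite{FSS}, and above a threshold that tends to $1/2$ as $d\to\infty$ in \cite{Mor}; see \cite{GhS} for positive temperature.

For equation \eqref{e:AC}, Gallay and Slijep\v{c}evi\'c \cite{GaS} showed that in dimension at most two bounded solutions spend most of their time, locally, near the set of equilibria. In dimension one, Carr and Pego \cite{CP} described the slow motion of well separated walls, and Eckmann and Rougemont \cite{ER} constructed special data that coarsen forever. The method of Kohn and Otto \cite{KO} for related equations bounds the speed of coarsening from above; because of the unstable equilibria, no bound from below can hold for all data. The closest work on random data is that of Hairer, L\^e and Rosati \cite{HLR}. In a scaling limit of the initial field, they prove that walls form on the nodal set of a Gaussian field and then move by mean curvature. A weakly critical scaling is studied in \cite{GRZ}. These results concern time windows tied to a small parameter. For a fixed Gaussian field and $t\to\infty$, we know of no earlier proof of any of the three predictions.

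We prove all three, in every dimension and with no small parameter. Our first result (Theorem \ref{t:order}) is that the energy per unit volume is at most $C/\log t$, uniformly in $h$. For $d\ge2$ and isotropic data, Theorem \ref{t:cross} shows that at most times the origin lies, with probability bounded below, in a domain whose radius is a power of $t$. Our main result (Theorem \ref{t:main}) states that the model is of type $\I$ for $h=0$, and that $u(t,\cdot)$ converges in probability to the sign of $h$ for every $h\neq0$.

The strategy comes from \cite{DL}. There, the finiteness of the available energy restricts the shapes that can be seen at late times. Attractiveness and symmetry then show that a ball lies in the plus phase with a probability bounded below \emph{independently of its radius}, and ergodicity turns this into type $\I$. We follow this scheme and add two steps to it. The first replaces the coin tosses, which on a lattice trigger every available lowering of the energy. A deterministic flow can linger near an unstable equilibrium, but while it does so its response to a change of the initial datum grows exponentially. For Gaussian data the expected response grows at most polynomially (Lemma \ref{l:response}), and so unstable shapes are rare (Lemma \ref{l:defect}). The second step is to notice that a radius-independent bound at $h=0$ also decides the case $h\ne0$. A suitable observable of a large ball is almost unchanged by translations. Hence each piece of the noise has a small influence on it, and it has a sharp threshold in $h$ (Lemma \ref{l:threshold}).

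Section \ref{s:prelim} collects the facts we need on the equation and on Gaussian fields, and defines the model. Section \ref{s:main} contains the three theorems and their proofs. Section \ref{s:examples} gives examples showing the role of the hypotheses and lists what is left open.

\section{Preliminaries}\label{s:prelim}

Subsection \ref{s:pde} is deterministic, Subsection \ref{s:gauss} deals with the initial field, and Subsection \ref{s:model} combines the two. We write $B(R)$ for the closed ball of radius $R$ about the origin, $P_t=e^{t\Delta}$, $u_t=\partial_tu$ and $a_+=\max(a,0)$. Unless otherwise indicated, the positive constants $c,C$ depend only on $d$ and on the mollifier, and may change from line to line.

\subsection{The equation and its linearization}\label{s:pde}

Let $u_0$ be smooth, with $u_0$ and $\nabla u_0$ of at most polynomial growth. The difference of two solutions $u,\tilde u$ of \eqref{e:AC} solves a linear heat equation with potential $1-(u^2+u\tilde u+\tilde u^2)\le1$. Hence $|u-\tilde u|\le e^tP_t|u_0-\tilde u_0|$ by the Feynman--Kac formula. By approximation with bounded data, there is therefore a unique classical solution of polynomial growth with datum $u_0$. We associate with it the operator
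\[
\calL=\partial_t-\Delta-V,\qquad V=1-3u^2\le1 .
\]
The following facts are standard.
\begin{description}
\item[(E1)] The equation is attractive: if $u_0\le\tilde u_0$ then $u\le\tilde u$.
\item[(E2)] One has $|u|\le(1-e^{-2t})^{-1/2}$, since the right-hand side is a solution that is infinite at $t=0$. By interior regularity, for $t\ge1$ each derivative of $u$ is bounded by a constant independent of $u_0$.
\item[(E3)] The solution of $\calL w=0$, $w(0,\cdot)=\phi$, is $G_t\phi(x)=\int G_t(x,dy)\phi(y)$, where the Feynman--Kac kernel satisfies $0\le G_t\le e^tP_t$ and $G_t1>0$. The derivative of $u(t,\cdot)$ with respect to $u_0$ in the direction $\phi$ is $G_t\phi$, and $\nabla u(t,\cdot)=G_t\nabla u_0$.
\item[(E4)] If a smooth function $w$ is bounded above, $w(t_0,\cdot)\le0$, and $\calL w\le0$ wherever $w>0$, then $w\le0$ for all $t\ge t_0$.
\end{description}

Two quantities will be used throughout:
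\[
z=1-u^2,\qquad S=z^2-2|\nabla u|^2 .
\]
The \emph{discrepancy} $S$ vanishes for the pure phases and for the flat wall $\tanh(x_1/\sqrt2)$. Since $(\partial_t-\Delta)z=2|\nabla u|^2-2u^2z$, we have
\begin{equation}\label{e:Lz}
\calL z=-S .
\end{equation}
Modica \cite{Mod} proved that $S\ge0$ for bounded equilibria, and Ilmanen \cite{Ilm} used the fact that this inequality is preserved by the flow. We need a version for arbitrary data.

\begin{lemma}\label{l:modica}
There is $C_0$ such that $\sqrt2\,|\nabla u|\le z+C_0e^{-t}$ for all $t\ge1$. In particular, $S\ge-Ce^{-t}$ wherever $z>0$ and $t\geq 1$.
\end{lemma}

\begin{proof}
Let $\beta=C_0e^{-t}$ with $C_0\ge1$, and let $y=z+\beta$. By (E2), $z\ge-(e^{2t}-1)^{-1}\ge-e^{-t}$ for $t\geq1$, so $y\ge0$. By \eqref{e:Lz},
\[
\calL y=2|\nabla u|^2-z^2-(2-3u^2)\beta=2|\nabla u|^2-y^2+\beta(u^2+\beta)\ge2|\nabla u|^2-y^2 .
\]
Fix a unit vector $n$ and put $w=\sqrt2\,n\cdot\nabla u-y$. Since $\calL\nabla u=0$, we get $\calL w\le y^2-2|\nabla u|^2$, which is negative wherever $w>0$. By (E2), $w(1,\cdot)\le0$ if $C_0$ is large enough. Now apply (E4).
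\end{proof}

\subsection{Notation and basic properties of Gaussian fields}\label{s:gauss}

Fix $q\in C_c^\infty(\R^d)$ with $q\ge0$ and $q\not\equiv0$. Let $W$ be a white noise on $\R^d$, write $W(k)=\int k\,dW$ for $k\in L^2(\R^d)$, and set
\[
X(x)=W\bigl(q(x-\cdot)\bigr).
\]
The field $X$ is smooth, centred and stationary, and almost surely $X$ and $\nabla X$ grow at most polynomially. Its covariance $K(x)=\mE[X(0)X(x)]$ is continuous, non-negative and compactly supported, with $K(0)>0$. In particular $X$ is ergodic under translations.

We recall some Gaussian calculus (see \cite{Bog}). Shifting $W$ by $k\in L^2(\R^d)$ shifts $X$ by $q*k$. Call a bounded function $F$ of $W$ \emph{regular} if it is Lipschitz with respect to such shifts, with a deterministic constant. It then has a gradient $DF$ with values in $L^2(\R^d)$, and
\begin{equation}\label{e:ibp}
\mE[F\,W(k)]=\mE\langle DF,k\rangle .
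\end{equation}
The Ornstein--Uhlenbeck semigroup $(O_s)_{s\ge0}$ satisfies $DO_s=e^{-s}O_sD$ and
\[
\Var F=2\int_0^\infty\mE\|DO_sF\|^2_{L^2(\R^d)}\,ds,\qquad
\|DO_sF\|_{L^2(\R^d)}\le\frac{\sup|F|}{\sqrt{e^{2s}-1}} .
\]
It is also hypercontractive: $\mE[(O_sY)^2]\le(\mE|Y|^p)^{2/p}$ for $p=1+e^{-2s}$.

The next lemma is a block form of the Gaussian analogue \cite{KMS} of Talagrand's inequality \cite{Tal}. The proof is that of Cordero-Erausquelin and Ledoux \cite{CEL}; we include it because our blocks are infinite-dimensional.

\begin{lemma}\label{l:talagrand}
Let $F$ be regular with $|F|\le1$. Tile $\R^d$ by unit cubes $Q$ and set $a_Q=\mE\|DF\|_{L^2(Q)}$. If $a_Q\le a\le1/2$ for every $Q$, then
\[
\Var F\le\frac{C}{\sqrt{\log(1/a)}}\sum_Qa_Q .
\]
\end{lemma}

\begin{proof}
Fix $s>0$ and $Q$, and let $Y=\|DO_sF\|_{L^2(Q)}$. Then $\mE Y\le a_Q$ and $Y\le M_s:=\max(1,s^{-1/2})$. Moreover $\|DO_{2s}F\|_{L^2(Q)}\le e^{-s}O_sY$. For $p=1+e^{-2s}$ we have $2/p=1+\tanh s$ and $2(p-1)/p\le1$. Hypercontractivity gives
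\[
\mE\|DO_{2s}F\|_{L^2(Q)}^2\le e^{-2s}\bigl(M_s^{p-1}a_Q\bigr)^{2/p}\le e^{-2s}M_s\,a^{\tanh s}\,a_Q .
\]
Therefore $\Var F\le4\sum_Qa_Q\int_0^\infty e^{-2s}M_s\,a^{\tanh s}\,ds$. Since $\tanh s\ge\frac12\min(s,1)$, the integral is at most $C/\sqrt{\log(1/a)}$.
\end{proof}

\subsection{The $\mathbf{AC(q,h)}$-model}\label{s:model}

We call \emph{$AC(q,h)$-model} the solution $u=u^h$ of \eqref{e:AC} with $u_0=h+X$. All values of $h$ are coupled through the same $X$. By (E1), $u^h$ is increasing in $h$. Moreover $u^{-h}$ has the law of $-u^h$.

\begin{definition}
The model is of \emph{type $\I$} if almost surely there are two sequences of times tending to infinity along which $u(t,\cdot)$ converges locally uniformly to $+1$ and to $-1$, respectively. In particular, $u(\cdot,x)$ then changes sign infinitely often for every $x$.
\end{definition}

A Gaussian vector with non-negative covariances is positively associated \cite{Pitt}. By (E1) and approximation, $u(t,\cdot)$ therefore satisfies the FKG inequality: $\mP(\calA\cap\calA')\ge\mP(\calA)\mP(\calA')$ for increasing events that are closed under locally uniform convergence.

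All the fields built from $u$ are stationary in space, and we omit the space variable inside expectations. The divergence of a bounded, Lipschitz, stationary vector field has mean zero. Hence the \emph{energy per unit volume}
\[
\calE(t)=\mE\Bigl[\tfrac12|\nabla u|^2+\tfrac14z^2\Bigr]
\]
satisfies $\calE'(t)=-\mE[u_t^2]$ for $t\ge1$. So $\calE$ is non-increasing and, by (E2),
\begin{equation}\label{e:diss}
\int_1^\infty\mE[u_t^2]\,dt\le\calE(1)\le C .
\end{equation}

We measure the response to the initial datum by
\[
v(t,\cdot)=G_t\sqrt{1+2|\nabla X|^2},
\]
which is a positive solution of $\calL v=0$. The second bound below is of the kind used in \cite{CCFS} for disordered systems: the response to a uniform shift is at most of the order of the square root of the relevant volume.

\begin{lemma}\label{l:response}
One has $z\le v$ everywhere, and $\mE\,v(t,0)\le Ct^{1+d/2}$ for all $t\ge1$.
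\end{lemma}

\begin{proof}
By (E3), $\sqrt2\,|\nabla u|\le v$. So \eqref{e:Lz} gives $\calL(z-v)\le v^2-z^2$, which is negative wherever $z>v$. At time zero $z\le1\le v$. The first claim follows from (E4).

Let $b=2\sqrt d\,t$, and let $B(b_0)$ contain the support of $q$. Put $k=\one_{B(b+b_0)}/\int q$. Then $q*k\ge0$ everywhere and $q*k=1$ on $B(b)$. The function $u(t,0)$ is regular, with $\langle Du(t,0),k\rangle=G_t(q*k)(0)$. By \eqref{e:ibp} and (E2),
\[
\mE\,G_t\bigl(0,B(b)\bigr)\le\mE[u(t,0)W(k)]\le C\|k\|_{L^2}\le Ct^{d/2}.
\]
The heat kernel gives mass at most $2de^{-t}$ to the complement of $B(b)$, so $G_t(0,\cdot)$ gives it mass at most $2d$. Thus $\mE\,G_t1(0)\le Ct^{d/2}$. Finally, let $\phi=\sqrt{1+2|\nabla X|^2}$, which has Gaussian tails. From $\phi\le t+\phi\one_{\{\phi>t\}}$ we get
\[
\mE\,v(t,0)\le t\,\mE\,G_t1(0)+e^t\,\mE\bigl[\phi\one_{\{\phi>t\}}\bigr]\le Ct^{1+d/2}. \qedhere
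\]
\end{proof}

\section{Main results}\label{s:main}

For a field $Y$ that is stationary in space, we write
\[
\langle Y\rangle_T=\frac1T\int_T^{2T}\mE\,Y(t,0)\,dt .
\]
We first show that the discrepancy is small at late times. By \eqref{e:Lz}, a positive discrepancy makes $z$ a strict subsolution of the equation solved by $v$. This forces $v$ to grow, and Lemma \ref{l:response} limits the growth. The argument is a dynamical relative of the instability of non-constant equilibria in convex domains \cite{CH,Mat}, and the computation is a parabolic form of Picone's identity.

\begin{lemma}\label{l:defect}
For every $h\in\R$ and $T\ge2$,
\[
\bigl\langle\,|u_t|+z_+|S|\,\bigr\rangle_T\le C\,\frac{\log T}{\sqrt T}.
\]
\end{lemma}

\begin{proof}
The bound on $\langle|u_t|\rangle_T$ follows from \eqref{e:diss} and the Cauchy--Schwarz inequality.

Let $\ell=\log v$. Where $v\le1$, Lemma \ref{l:response} gives $z_+|\ell|\le v|\log v|\le1$. Where $v>1$, we have $z_+|\ell|\le\log(e+v)$. The function $\log^2(e+\cdot)$ is concave on $[0,\infty)$, so Jensen's inequality and Lemma \ref{l:response} give
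\begin{equation}\label{e:log}
\mE[z_+^2\ell^2]\le C\log^2T\qquad\text{for }t\in[T,2T].
\end{equation}

We have $\partial_t\ell=\Delta\ell+|\nabla\ell|^2+V$ and $\partial_tz=\Delta z+Vz-S$. Multiply the first equation by $z_+^2$ and the second by $z_+$, and subtract. The potential cancels. With $J=z_+\nabla\ell-\nabla z_+$ we obtain, almost everywhere,
\begin{equation}\label{e:picone}
z_+^2\,\partial_t\ell-\tfrac12\partial_t(z_+^2)=z_+S+|J|^2+\dive(z_+J).
\end{equation}
Here the field $z_+J=z_+^2\nabla\ell-z_+\nabla z$ is locally Lipschitz. Let $\chi\in C_c^\infty(\R^d)$ with $\int\chi^2=1$. Since $z_+\le1$,
\[
\int\chi^2\bigl(|J|^2+\dive(z_+J)\bigr)=\int\bigl(\chi^2|J|^2-2\chi z_+J\cdot\nabla\chi\bigr)\ge-\int|\nabla\chi|^2 .
\]
The left-hand side of \eqref{e:picone} equals $\partial_t\bigl(z_+^2(\ell-\tfrac12)\bigr)+4z_+\ell\,uu_t$, and $|u|\le1$ wherever $z_+\ne0$. We multiply \eqref{e:picone} by $\chi^2$, integrate over $[T,2T]\times\R^d$, and then take expectations. By stationarity,
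\[
\int_T^{2T}\mE[z_+S]\,dt\le T\int|\nabla\chi|^2+\Bigl[\mE\bigl[z_+^2(\ell-\tfrac12)\bigr]\Bigr]_{T}^{2T}+4\int_T^{2T}\mE\bigl[z_+|\ell|\,|u_t|\bigr]\,dt .
\]
The first term can be made arbitrarily small by dilating $\chi$. The second is at most $C\log T$ by \eqref{e:log}. The third is at most $C\sqrt T\log T$ by \eqref{e:diss}, \eqref{e:log} and the Cauchy--Schwarz inequality. Finally, $z_+|S|\le z_+S+Ce^{-t}$ by Lemma \ref{l:modica}.
\end{proof}

We can now prove that the system orders.

\begin{theorem}\label{t:order}
For every $d\ge1$ and $h\in\R$, the $AC(q,h)$-model satisfies
\[
\calE(t)\le\frac{C}{\log t}\qquad\text{for all }t\ge2,
\]
where $C$ depends only on $d$ and $q$.
\end{theorem}

\begin{proof}
Let $g$ be a bounded, Lipschitz, piecewise smooth function. The divergence of $g(u)\nabla u$ has mean zero, so \eqref{e:AC} gives
\[
\mE[g(u)u_t]=-\mE[g'(u)|\nabla u|^2]+\mE[g(u)uz].
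\]
At the corners of $g$ we may set $g'=0$, because $\nabla u=0$ almost everywhere on a level set of $u$. Substituting $2|\nabla u|^2=z^2-S$, we get
\begin{equation}\label{e:level}
\mE\bigl[g'(u)z^2-2g(u)uz\bigr]=\mE\bigl[g'(u)S-2g(u)u_t\bigr].
\end{equation}

Let $\delta\in(0,1/2]$. Take $g(s)=s/(1-s^2)$ on the interval where $1-s^2\ge\delta$, and extend it continuously by a constant on each side. Where $z>\delta$ we have $g'(u)=(1+u^2)/z^2$, so the integrand on the left of \eqref{e:level} equals $z$. Where $z\le\delta$, that integrand is at least $-2z_+/\delta$. On the right we use $|g|\le\delta^{-1}$ and $0\le g'(u)\le2\delta^{-3}z_+$. Averaging in time and applying Lemma \ref{l:defect}, we find
\[
\langle z_+\rangle_T\le3\Bigl\langle\frac z\delta\,\one_{\{0<z\le\delta\}}\Bigr\rangle_T+C\delta^{-3}\,\frac{\log T}{\sqrt T}.
\]
We sum this over $\delta=2^{-j}$ for $1\le j\le m:=\lfloor\frac18\log_2T\rfloor$. Pointwise, $\sum_j2^jz\,\one_{\{0<2^jz\le1\}}\le2$. Moreover $\sum_{j\le m}2^{3j}\le2T^{3/8}$. Hence $m\langle z_+\rangle_T\le C$.

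By Lemma \ref{l:modica} and the bound $z\ge-e^{-t}$, we have $\frac12|\nabla u|^2+\frac14z^2\le C(z_++e^{-2t})$. As $\calE$ is non-increasing, $\calE(2T)\le C\langle z_+\rangle_T+Ce^{-2T}\le C/\log T$ for large $T$. Bounded times are covered by (E2).
\end{proof}

This gives a lower bound, independent of the radius, on the probability that a ball lies in the plus phase.

\begin{lemma}\label{l:balls}
Let $\epsilon\in(0,1)$, $R\ge1$ and $t\ge2$. With probability at least $1-C_\epsilon R^d/\log t$, either $u(t,\cdot)>1-\epsilon$ on $B(R)$ or $u(t,\cdot)<-1+\epsilon$ on $B(R)$. For $h=0$ these two events have the same probability.
\end{lemma}

\begin{proof}
If neither event occurs, then $|u(t,x)|\le1-\epsilon$ for some $x\in B(R)$. By the gradient bound in (E2), $z\ge\epsilon/2$ on a ball of radius $c\epsilon$ about $x$. Hence $\int_{B(R+1)}z^2\ge c_\epsilon$. Since $\mE[z^2]\le4\calE(t)$, Markov's inequality and Theorem \ref{t:order} give the first claim. The second follows from the symmetry $u\mapsto-u$.
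\end{proof}

The balls of Lemma \ref{l:balls} have only logarithmic size. For $d\ge2$ a crossing argument gives much larger ones. We begin with its geometric part, which takes the place of the planar shrink property of \cite{DL}: where $u_t$ and $S$ are small, a wall can neither bend nor end.

\begin{lemma}[Flat walls]\label{l:flat}
There is $\epsilon_0>0$ with the following property. Let $t\geq 1$ and $R\ge1$, and suppose that at time $t$
\begin{equation}\label{e:good}
\int_{B(R+1)}\bigl(|u_t|+z_+|S|\bigr)\,dx\le\epsilon_0R^{-8}.
\end{equation}
If $x_0\in B(R)$ and $|u(t,x_0)|\le1/2$, then there is a unit vector $n$ such that, for $x\in B(R)$,
\[
u(t,x)>0\ \text{ if }\ n\cdot(x-x_0)=2,\qquad u(t,x)<0\ \text{ if }\ n\cdot(x-x_0)=-2 .
\]
\end{lemma}

\begin{proof}
Let $\epsilon$ denote the integral in \eqref{e:good}. Where $|u|<1$, set $\varphi=\sqrt2\artanh u$. Then $\nabla u=z\nabla\varphi/\sqrt2$, and \eqref{e:AC} gives
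\begin{equation}\label{e:phi}
|\nabla\varphi|^2=1-\frac S{z^2},\qquad\Delta\varphi=\frac{\sqrt2\,u_t}z-\frac{\sqrt2\,uS}{z^2}.
\end{equation}
Let $U=\{x\in B(R):|u|<1,\ |\varphi|<4\}$, and note that $|\varphi(x_0)|<1$. By (E2), each point of $U$ is the centre of a ball $B'\subset B(R+1)$ of fixed radius on which $z\ge c$. Thus $S$ and $u_t$ have norm at most $C\epsilon$ in $L^1(B')$. We apply to them the Gagliardo--Nirenberg inequality
\[
\|f\|_{C^2(B')}\le C\|f\|_{L^1(B')}^{1/2}\|f\|_{C^{d+4}(B')}^{1/2}.
\]
By (E2), both have norm at most $C\epsilon^{1/2}$ in $C^2(B')$. By \eqref{e:phi}, on $U$ we therefore have $\bigl||\nabla\varphi|-1\bigr|\le C\epsilon^{1/2}$ and
\[
|\nabla^2\varphi|^2=\tfrac12\Delta|\nabla\varphi|^2-\nabla\varphi\cdot\nabla\Delta\varphi\le C\epsilon^{1/2}.
\]
So $|\nabla^2\varphi|\le C\epsilon_0^{1/4}R^{-2}$ on $U$.

Let $n$ be the direction of $\nabla\varphi(x_0)$, and take $x\in B(R)$ with $|n\cdot(x-x_0)|=2$. Let $y$ move along the segment from $x_0$ to $x$. If $\epsilon_0$ is small, Taylor's formula gives
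\[
|\varphi(y)-\varphi(x_0)-n\cdot(y-x_0)|\le\tfrac12
\]
as long as $y$ has not left $U$. This implies $|\varphi(y)|\le7/2$, so $y$ never leaves $U$. At $y=x$ the same inequality shows that $\varphi(x)$ has the sign of $n\cdot(x-x_0)$.
\end{proof}

For $j=1,2$, let $I_j$ be the set of unit vectors making an angle of at most $\pi/12$ with the $j$-th coordinate vector. Let $\kappa=\kappa(d)>0$ be the normalized surface measure of $I_j$.

\begin{definition}[Cross]
Let $d\ge2$ and $r\ge2$. A hyperplane $H$ is \emph{positive} at time $t$ if it meets $B(2r)$ and $u(t,\cdot)\ge0$ on $H\cap B(8r)$. We denote by $\calA_j$ the event that some positive hyperplane has a normal in $I_j$. We say that there is a \emph{cross} if $\calA_1\cap\calA_2$ occurs.
\end{definition}

The next proof adapts the use of rotations and of the FKG inequality in \cite{DL}; see also \cite{CDN} for the square lattice. A wall near the origin produces one arm of a cross. Symmetry and positive correlations then produce both arms with probability bounded below, and a cross leaves no room for a wall.

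\begin{theorem}\label{t:cross}
Let $d\ge2$, let $q$ be radial, and let $0<\alpha<1/(2d+16)$. As $T\to\infty$, for all $t\in[T,2T]$ outside a set of measure $o(T)$,
\[
\mP\bigl(u^0(t,\cdot)>\tfrac12\text{ on }B(T^\alpha)\bigr)\ge\kappa^2/16 .
\]
\end{theorem}

\begin{proof}
Let $r=T^\alpha$ and $R=8r$, and let $\calH_t$ be the event \eqref{e:good}. By Markov's inequality and Lemma \ref{l:defect},
\[
\frac1T\int_T^{2T}\mP(\calH_t^c)\,dt\le CR^{d+8}\,\frac{\log T}{\sqrt T}\longrightarrow0 .
\]
It is therefore enough to consider a time $t$ with $\mP(\calH_t^c)\le\kappa^2/8$. Let $\calM$ be the event that $|u(t,\cdot)|\le1/2$ somewhere in $B(r)$, and put $s=\mP(\calH_t\cap\calM)$.

By Lemma \ref{l:flat}, on $\calH_t\cap\calM$ there is a positive hyperplane. The law of $u(t,\cdot)$ is invariant under rotations, and a uniform random rotation sends a given unit vector into $I_j$ with probability $\kappa$. Hence $\mP(\calA_j)\ge\kappa s$. The events $\calA_j$ are closed and increasing, so the FKG inequality gives
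\begin{equation}\label{e:fkg}
\mP(\calA_1\cap\calA_2)\ge\kappa^2s^2 .
\end{equation}

We claim that there is no cross on $\calH_t\cap\calM$. On this event Lemma \ref{l:flat} also provides a hyperplane $H'$ that meets $B(2r)$ and has $u<0$ on $H'\cap B(R)$. The normal lines of the two arms of a cross make an angle of at least $\pi/3$. So one arm $H$ has a normal line at angle at least $\pi/6$ from that of $H'$. The point $x$ of $H\cap H'$ nearest to the origin then satisfies
\[
|x|^2\le\frac{2(2r)^2}{1-\cos(\pi/6)}<R^2 .
\]
At this point we would have both $u\ge0$ and $u<0$. The claim follows.

By the claim and \eqref{e:fkg}, $\kappa^2s^2\le1-s$, which implies $1-s\ge\kappa^2/4$. Thus $\mP(\calM^c)\ge1-s-\mP(\calH_t^c)\ge\kappa^2/8$. On $\calM^c$ either $u>1/2$ on $B(r)$ or $u<-1/2$ on $B(r)$, and for $h=0$ these events are equally likely.
\end{proof}

We now show that any positive bias raises a radius-independent lower bound to a probability close to one. The use of translations to make influences small is in the spirit of \cite{BKS}.

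\begin{lemma}\label{l:threshold}
There is $\rho_0$ such that the following holds for all $t\ge1$ and $\rho\ge\rho_0$. If
\[
\mP\bigl(u^0(t,\cdot)>\tfrac12\text{ on }B(\rho^2)\bigr)\ge p>0,
\]
then for every $h>0$
\[
\mP\bigl(u^h(t,\cdot)>0\text{ on }B(\rho)\bigr)\ge1-\frac{C}{p\,h\sqrt{\log\rho}}-Ce^{-\rho/2}.
\]
The constants $\rho_0$ and $C$ do not depend on $t$, $p$ or $h$.
\end{lemma}

\begin{proof}
Fix a smooth non-increasing function $g$ with $g=1$ on $(-\infty,1/4]$ and $g=0$ on $[1/2,\infty)$. For $h\ge0$ and $y\in\R^d$, define
\[
N_y=\int e^{-|x-y|/\rho}\,g\bigl(u^h(t,x)\bigr)\,dx,\qquad F_y=e^{-N_y},\qquad F=F_0 .
\]
Since $|\nabla_yN_y|\le N_y/\rho$ and $N_ye^{-N_y}\le1$, we have
\begin{equation}\label{e:shift}
|F_y-F|\le|y|/\rho .
\end{equation}
By (E3), the derivative of $F$ with respect to the initial datum is the non-negative measure
\[
\mu=F\int e^{-|x|/\rho}\,\bigl|g'\bigl(u^h(t,x)\bigr)\bigr|\,G_t(x,\cdot)\,dx,
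\]
whose mass is at most $C\rho^de^t$. Hence $F$ is regular. Writing $\bar\mu=\mE\mu$, we have
\begin{equation}\label{e:DF}
DF=\int q(x-\cdot)\,\mu(dx),\qquad\frac d{dh}\mE F=\bar\mu(\R^d).
\end{equation}

We first show that $\bar\mu$ is spread out. Let $A(x)=\mE[F\,X(x)]$. By stationarity $A(x)=\mE[F_y\,X(x+y)]$ for every $y$. We average this over $y\in B(\sqrt\rho)$ and replace $F_y$ by $F$ using \eqref{e:shift}. Since $K$ is integrable, the average of $X$ over a ball of radius $\sqrt\rho$ has variance at most $C\rho^{-d/2}$. Therefore
\[
A(x)\le C\rho^{-1/2}+C\rho^{-d/4}\le C\rho^{-1/4}\qquad\text{for all }x .
\]
On the other hand, \eqref{e:ibp} and \eqref{e:DF} give $A=K*\bar\mu$. The function $K$ is non-negative, and it is bounded below near the origin. It follows that $\bar\mu$ gives mass at most $C\rho^{-1/4}$ to every unit cube.

By \eqref{e:DF}, $a_Q=\mE\|DF\|_{L^2(Q)}\le\|q\|_{L^2}\,\bar\mu(Q+\operatorname{supp}q)$. Thus $a_Q\le C\rho^{-1/4}$ and $\sum_Qa_Q\le C\bar\mu(\R^d)$. For $\rho\ge\rho_0$, Lemma \ref{l:talagrand} gives
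\begin{equation}\label{e:russo}
\Var F\le\frac C{\sqrt{\log\rho}}\,\frac d{dh}\mE F .
\end{equation}

Let $\eta=\int_{|x|>\rho^2}e^{-|x|/\rho}dx\le Ce^{-\rho/2}$. Since $u^h\ge u^0$, the hypothesis gives $\mP(F\ge1-\eta)\ge p$ for every $h\ge0$. Put $f(h)=1-\eta-\mE F$, which is non-increasing. Whenever $f(h)>0$ we have $\Var F\ge pf(h)^2$, so \eqref{e:russo} gives $(1/f)'\ge cp\sqrt{\log\rho}$. If $f(h)>0$, we can integrate this over $[0,h]$. In all cases we obtain
\[
\mE[1-F]=f(h)+\eta\le\frac C{p\,h\sqrt{\log\rho}}+\eta .
\]
Finally, suppose that $u^h(t,x)\le0$ for some $x\in B(\rho)$. By (E2), $u^h\le1/4$ on a ball of fixed radius about $x$. Then $N_0\ge c$, and so $1-F\ge c$. Markov's inequality completes the proof.
\end{proof}

We have now all the ingredients of the main result.

\begin{theorem}\label{t:main}
Let $d\ge1$ and consider the $AC(q,h)$-model. Convergence of functions is understood to be locally uniform.
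\begin{enumerate}
\item If $h=0$, then the model is of type $\I$. Moreover, as $t\to\infty$, the law of $u(t,\cdot)$ converges to $\frac12(\delta_{+1}+\delta_{-1})$.
\item If $h>0$, then $u(t,\cdot)\to+1$ in probability. More precisely, for $t\ge3$,
\[
\mP\bigl(u(t,0)\le0\bigr)\le\frac C{\min(h,1)\sqrt{\log\log t}} .
\]
\item If $h>0$, $d\ge2$, $q$ is radial and $0<\gamma<1/(4d+32)$, then
\[
\lim_{T\to\infty}\frac1T\int_T^{2T}\mP\bigl(u(t,\cdot)>0\text{ on }B(T^\gamma)\bigr)\,dt=1 .
\]
\end{enumerate}
For $h<0$, statements (2) and (3) hold with $-u$ and $|h|$ in place of $u$ and $h$.
\end{theorem}

\begin{proof}
(1) By Lemma \ref{l:balls} and (E2), for every integer $k\ge2$ and each choice of sign,
\[
\lim_{t\to\infty}\mP\Bigl(\sup_{B(k)}|u(t,\cdot)\mp1|<1/k\Bigr)=\frac12 .
\]
This is the convergence in law. Let $E_k$ be the event that $\sup_{B(k)}|u(m,\cdot)-1|<1/k$ for infinitely many integers $m$. By the reverse Fatou lemma, $\mP(E_k)\ge1/2$. The events $E_k$ decrease, so their intersection $E$ has probability at least $1/2$. Now $E$ is the event that the constant $+1$ is a limit point of the sequence $u(m,\cdot)$, and it is invariant under translations. By ergodicity, $\mP(E)=1$. The same holds for $-1$ by symmetry.

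(2) We may assume that $t$ is large. Let $\rho=c_1(\log t)^{1/(2d)}$. If $c_1$ is small enough, Lemma \ref{l:balls} with $\epsilon=1/2$ and $R=\rho^2$ shows that the hypothesis of Lemma \ref{l:threshold} holds with $p=1/4$. Hence the probability that $u^h(t,\cdot)\le0$ somewhere in $B(\rho)$ is at most $C/(\min(h,1)\sqrt{\log\log t})$. This gives the stated bound. Now apply Lemma \ref{l:balls} to $u^h$ with fixed $\epsilon$ and $R$. The negative alternative has probability tending to zero, so $u^h(t,\cdot)>1-\epsilon$ on $B(R)$ with probability tending to one. Together with (E2), this proves the convergence.

(3) Let $\rho=T^\gamma$. By Theorem \ref{t:cross} with $\alpha=2\gamma$, the hypothesis of Lemma \ref{l:threshold} holds with $p=\kappa^2/16$ for all $t\in[T,2T]$ outside a set of measure $o(T)$. That lemma gives the claim.

The case $h<0$ follows because $u^{-h}$ has the law of $-u^h$.
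\end{proof}

\section{Examples and conclusions}\label{s:examples}

Two examples show that the results depend on the local randomness of the initial field, and not only on its symmetries.

\begin{example}
Let $U$ be the periodic solution of $U''+U-U^3=0$ with $U(0)=1/2$ and $U'(0)=0$. Let $u_0(x)=U(x_1+\theta)$, where $\theta$ is uniform over a period. This field is stationary, ergodic and symmetric in law under a change of sign. It is an equilibrium, so it never orders. Lemma \ref{l:modica} and the bound \eqref{e:diss} still hold; what fails is the polynomial bound of Lemma \ref{l:response}.
\end{example}

\begin{example}
Let $u_0\equiv h+\xi$, where $\xi$ is a single standard Gaussian variable. This is a stationary Gaussian field with positive correlations. The solution converges to the sign of $h+\xi$. Hence it orders, but it is not of type $\I$ for $h=0$, and no value of $h$ selects a phase.
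\end{example}

Several questions remain. For $d\ge2$ and $h=0$, the predicted size of the domains is $t^{1/2}$ (see \cite{AC,Bray}). Theorem \ref{t:cross} gives a smaller exponent, and only with probability bounded below and for most times. The rate in Theorem \ref{t:order} is the one predicted for $d=1$, and it should be far from the truth for $d\geq2$. For $h\ne0$ we have proved convergence in probability, and we do not know whether it holds almost surely.

Finally, our results do not settle the corresponding conjectures for the stochastic Ising model on $\mathbb Z^d$. Lemma \ref{l:defect} relies on the absence of lattice pinning. Lemma \ref{l:threshold} relies on the fact that all the randomness is in the initial datum. The second point is a real difference between the two models: on $\mathbb Z$ the Ising dynamics is of type $\I$ for every $p\in(0,1)$ (see \cite{Arr,NNS}), whereas by Theorem \ref{t:main} the Allen--Cahn equation selects the majority phase even in dimension one.

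\end{document}
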